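# Succinct Dictionaries for Sets without Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dictionary stores up to $n$ keys from $[u]$ and answers membership queries. Its *redundancy* is the number of bits it uses beyond $\mathrm{OPT}=\log\binom un$. For $u=n^{1+\Theta(1)}$, Li, Liang, Yu and Zhou proved that a dictionary with insertions and deletions needs $\omega(n)$ redundancy to run in constant time, and needs $\Omega(\log(n/R))$ time when its redundancy is $R<n$.

We show that this trade-off disappears, in the amortized sense, when keys are never deleted. We give an insertion-only dictionary with worst-case constant query time and expected amortized constant insertion time, whose redundancy is

- $\sqrt n\,\mathrm{polylog}\,n$ bits on the word RAM, including all tables, hash functions and working memory;
- $\mathrm{polylog}\,n$ bits in the cell-probe model with shared randomness.

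As a consequence, a static dictionary with $\mathrm{OPT}+n^{\epsilon}$ bits and worst-case constant query time can be built in expected linear time.

## 1 Introduction

A dictionary of capacity $n$ maintains a set of at most $n$ keys from $[u]$ in a memory of fixed size. We call it *incremental* if it supports

- insert($x$): add $x$ to the set;
- query($x$): report whether $x$ is in the set.

We call it *dynamic* if it also supports deletions. Throughout, $u=n^{1+\Theta(1)}$.

For dynamic dictionaries, saving space provably costs time. Bender, Farach-Colton, Kuszmaul, Kuszmaul and Liu [BFK+22] achieved redundancy $O(n\log^{(k)}n)$ with $O(k)$ time per operation. Li, Liang, Yu and Zhou [LLYZ23] proved this optimal in the cell-probe model. They also proved that redundancy $R<n$ forces time $\Omega(\log(n/R))$. Static dictionaries behave very differently, as redundancy $n^\epsilon$ is compatible with constant query time [Yu20, HLY+25].

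The hard instance of [LLYZ23] keeps the dictionary full by alternating deletions and insertions, so it leaves the incremental case open. Does an incremental dictionary behave like a dynamic one or like a static one? The corresponding question was recently answered for retrieval [KPX+25] and for open addressing [FKK26]. For succinct dictionaries, the best redundancy we know of with constant-time insertions is still $O(n\log^{(k)}n)$ for constant $k$.

### 1.1 Main Results

We show that, in amortized cost, the incremental case behaves like the static one.

**Theorem 1 (Incremental dictionary, informal).** *There is an incremental dictionary on the word RAM that uses $\mathrm{OPT}+\sqrt n\,\mathrm{polylog}\,n$ bits in total, answers queries in worst-case constant time, and performs insertions in expected amortized constant time. It reports failure with polynomially small probability.*

At this redundancy, a dynamic dictionary needs $\Omega(\log n)$ time. If memory used only in the course of one insertion is not counted, our redundancy drops to $n^\epsilon$. In the cell-probe model it drops to $\mathrm{polylog}\,n$ (Section 7).

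**Theorem 2 (Static dictionary, informal).** *For every constant $\epsilon>0$, a static dictionary with $\mathrm{OPT}+n^\epsilon$ bits and worst-case constant query time can be constructed in $O(n)$ expected time.*

The space and query bounds match those of Hu, Liang, Yu, Zhang and Zhou [HLY+25], whose theorem does not bound the construction time. Their result also covers associated values and universes as small as $2n$, which ours does not.

Our insertion bound is amortized, and some individual insertions take linear time. We do not determine the best bound that can hold for each insertion separately.

### 1.2 Related Work

**Dynamic Succinct Dictionaries.** Raman and Rao [RR03] gave a succinct dictionary with amortized constant update time. Arbitman, Naor and Segev [ANS10] obtained worst-case bounds with high probability. Liu, Yin and Yu [LYY20] obtained such bounds for growing sets of unknown size, with $O(\log\log\log u)$ wasted bits per key. Li, Liang, Yu and Zhou [LLYZ24] reached redundancy $o(n)$, necessarily with super-constant time.

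**Static Succinct Dictionaries.** Pătraşcu [Pat08] achieved redundancy $n/\mathrm{polylog}\,n$. Yu [Yu20] achieved $n^\epsilon$ with expected constant query time, and Hu et al. [HLY+25] made the query time worst-case.

**Data Structures without Deletions.** Kuszmaul, Putterman, Xu, Zhou and Zhou [KPX+25] showed that incremental retrieval needs less space than dynamic retrieval. Their construction temporarily spends the memory reserved for keys that have not yet arrived, and we use this idea too. Farach-Colton, Krapivin and Kuszmaul [FKK26] showed that an open-addressed table can be filled completely in constant expected time per operation. Such a table stores whole keys, so its redundancy is $\Theta(n\log n)$.

### 1.3 Previous Construction

Our starting point is the *data block* idea of Liu, Yin and Yu [LYY20]. They hash the keys to buckets and append each new key to an *open* block, whose format is wasteful but easy to update. A full block is *sealed*, meaning that it is rewritten in a compact static format. Queries are guided by the shortest distinguishing prefixes of the keys, following [BFG+18]. Sealed blocks are never merged, so the structure remembers which block each key arrived in. This information costs more than a constant number of bits per key.

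We also build on the static dictionary of [HLY+25]. It encodes buckets of polylogarithmic size almost optimally and splits each encoding into a fixed-length part and a short variable-length part. A sparse linear system, called *augmented retrieval*, stores the variable-length parts without pointers.

### 1.4 Our Techniques

We merge each full open block into the sealed data, which erases the arrival order. The difficulty is to pay for the merges.

When $r$ keys are still to come, about $r\log(u/n)$ bits of memory are idle. An open block wastes only $O(\log\log n)$ bits per key, so the idle memory holds all but a $1/\sqrt{\log n}$ fraction of those $r$ keys. Hence a constant number of merges brings us to $r=O(n/B)$, where $B$ is the polylogarithmic size of a *group* of keys. From then on, we can afford to re-encode a whole group for every insertion.

At that point, however, there is no longer room for a pointer per group. We give an explicit form of augmented retrieval, based on the fast Fourier transform, that can be rebuilt from scratch in $O(n/\log^2n)$ time. Each later merge reduces $r$ by a constant factor, so $O(\log n)$ rebuilds suffice.

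## 2 Preliminaries

### 2.1 Notations

We write $[m]=\{0,\dots,m-1\}$ and $L=\log n$, with logarithms to base 2. Fix constants $\alpha>0$, $0<\epsilon<1/2$ and $C\ge1$, and put $\delta=\epsilon/10$. We assume that $n^{1+\alpha}\le u\le n^{O(1)}$ and that $n$ is sufficiently large.

A *format* is a tuple $(A_1,\dots,A_m)$ of positive integers, each at most $n^{O(1)}$. An encoding in this format is an element of $\prod_i[A_i]$, and its coordinates are *symbols*. The *size* of the format is $\prod_iA_i$. We put $W=2^{\lceil L\rceil}$.

### 2.2 Computational Models

We use the word RAM with word size $w=\Theta(L)$, multiplication, division and random bits. Arithmetic on $O(L)$-bit integers takes constant time. The operation sequence is fixed independently of the random bits.

A *table* is read-only data that does not depend on the keys. Our tables take $O(n^{3\delta})$ words in total and are built in $O(n^{4\delta})$ expected time.

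### 2.3 Random Functions

Let $\kappa=2\lceil L\rceil$.

**Theorem 3 ([Sie04, Tho13]; [NR99, KNR09, ANS10]).** *Each of the following can be stored in $O(n^\delta)$ words, sampled in $O(n^{2\delta})$ expected time, and evaluated in worst-case constant time.*

1. *For any domain and range of size $n^{O(1)}$, a random function that is $\kappa$-wise independent outside an event of probability $n^{-C-3}$.*
2. *For even $v=\Theta(L)$, a random permutation of $\{0,1\}^v$ such that the images of any $\kappa$ distinct points are within statistical distance $n^{-C-3}$ of their images under a uniform permutation.*

**Theorem 4 ([BR94]).** *If $X$ is a sum of $\kappa$-wise independent variables in $[0,1]$ and has mean $\nu$, then*
$$\Pr[|X-\nu|\ge a]\le 8\big((\kappa\nu+\kappa^2)/a^2\big)^{\kappa/2}.$$

### 2.4 Standard Tools

We use five known results.

- **Dynamic perfect hashing [DKM+94].** Up to $\mu$ keys with values, each fitting in $O(1)$ words, can be kept in $O(\mu)$ words. Queries take worst-case constant time, and insertions take expected amortized constant time.
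- **Sorting [PT14].** Any $\mathrm{polylog}\,n$ integers of $O(L)$ bits can be sorted in linear time and space, using dynamic fusion trees.
- **Packed vectors [DPT10].** A vector of $N\le n$ entries from $[A]$, where $A\le n^{O(1)}$, can be stored in $N\log A+O(L^2)$ bits with constant-time reads and writes. The $O(L^2)$ term includes the constants of the encoding. Setting up the vector takes $O(N)+\mathrm{polylog}\,n$ time.
- **Interpolation [GG13, Ch. 10].** Over a prime field of size $n^{O(1)}$, interpolation at $N\le n$ distinct points takes $O(NL^3)$ time and $O(NL)$ words.
- **Primes [Gal72, Theorem 2].** Let $Q\to\infty$ through powers of 3, and suppose $Qx^{0.61}\le y\le x\le Q^{O(1)}$. Then $\psi(x+y;Q,1)-\psi(x;Q,1)\sim y/\varphi(Q)$. Here $\psi(x;Q,1)$ is the sum of the von Mangoldt function over the integers up to $x$ that are $1$ modulo $Q$.

## 3 Data Structures for Sets without Deletions

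### 3.1 The Succinct Incremental Dictionaries

**Theorem 5 (Incremental dictionary, formal).** *For every integer $1\le s\le\sqrt n$, there is an incremental dictionary of capacity $n$ with the following properties.*

1. *It occupies $\mathrm{OPT}+s\cdot\mathrm{polylog}\,n$ bits, plus $n^\epsilon$ bits of tables and hash functions. An insertion may use $O(n/s)$ further words of scratch space, which hold nothing between operations.*
2. *Every query takes $O(1)$ time.*
3. *Initialization takes $o(n)$ expected time. For every $i\le n$, the first $i$ insertions take $O(i)$ expected time.*
4. *For any operation sequence, a failure is reported with probability at most $n^{-C}$. Until then, every answer is correct.*

Taking $s=\lfloor\sqrt n\rfloor$ gives Theorem 1. An insertion first queries its key and ignores duplicates. We may therefore assume that exactly $n$ distinct keys are inserted.

**Partitioning the Universe.** We enlarge the universe slightly and divide it into $s$ *zones*. A zone has $\beta$ *bins*, a bin has $\gamma$ *groups*, a group has $b^h$ *leaves*, and a leaf is a copy of $\{0,1\}^v$. With $\lambda=\lceil3(C+3)/\delta\rceil$, the parameters are as follows.

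| Parameter | Value |
|---|---|
| $b$, $h$ | $b$ is the power of two in $[\sqrt L,2\sqrt L)$; $h=2(\lambda+13)$ |
| group universe $V=b^h2^v$ | $v$ is the least even integer with $V\ge2L^{12}u/n$ |
| $\gamma$, $\beta$ | $\gamma=\lceil L^{16}\rceil$; $\beta=\lceil u/(s\gamma V)\rceil$ |
| groups per zone, and in total | $\Gamma=\beta\gamma$; $G=s\Gamma$ |
| enlarged universe | $u'=GV$ |
| mean group load, and its tolerance | $B=n/G$; $\Delta=L^7$ |

Then $u\le u'<u+s\gamma V=(1+o(1))u$. Also $L^{12}\le B\le8L^{12}$ and $v=\Theta(L)$.

Write a key as $(x_0,x_1,x_2,x_3)\in[s\beta]\times[\gamma]\times[b^h]\times\{0,1\}^v$. The coordinates give its bin, group, leaf and position in the leaf. Every operation first replaces the key by its image under the permutation
$$\big(x_0+f_0(x_1,x_2,x_3),\ \ x_1+f_1(x_2,x_3),\ \ x_2+f_2(x_3),\ \ \sigma(x_3)\big).$$
Each sum is taken modulo the range of its coordinate. The functions $f_0,f_1,f_2$ and the permutation $\sigma$ are drawn independently from Theorem 3.

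A *shared prefix* of a set of strings is a prefix of at least two of them. A set is *good* if its part in every leaf has at most
$$j_0=\lceil (C+3)L/(\lambda\log L)\rceil$$
keys and at most $c_0L$ shared prefixes. Here $c_0$ is a large constant. Subsets of good sets are good.

**Lemma 6 (Loads).** *Let $c_1$ be a constant positive integer, and let $n_1=n-c_1G$. With probability at least $1-n^{-C}$, the following all hold.*

1. *After $n_1$ insertions, every bin has at most $\gamma B-(c_1-1)\gamma$ keys.*
2. *Every group has at least $B-\Delta$ keys after $n_1$ insertions, and at most $B+\Delta$ keys after $n$ insertions.*
3. *The final set is good.*

The proof is in Appendix A. We check the bin bound at each of the first $n_1$ insertions, and the other conditions whenever a group is encoded. A violation is reported as a failure.

**Measuring Space.** Define
$$q=u'/n-1,\qquad E=(1+1/q)^V,\qquad \Lambda(g,j)=g\log E+j\log q .$$
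We use $\Lambda(g,j)$ as the space budget for $j$ keys in $g$ groups. It is additive, and $\log q=\Theta(L)$. By the binomial theorem,
$$\sum_k\binom Vk q^{-k}=E,\qquad\text{so}\qquad \log\binom Vk\le\Lambda(1,k).\tag{1}$$

Put $\rho=n/u'$. Then $2^{-\Lambda(G,n)}=\rho^n(1-\rho)^{u'-n}$. Since $n$ is the mode of the binomial distribution with parameters $u'$ and $\rho$, we get $\Lambda(G,n)\le\log\binom{u'}n+\log(u'+1)$. Moreover,
$$\log\binom{u'}{n}-\log\binom un\le n\log\Big(1+\frac{u'-u}{u-n}\Big)=O(s\gamma L^{12}).$$
Therefore
$$\Lambda(G,n)\le\mathrm{OPT}+s\cdot\mathrm{polylog}\,n.\tag{2}$$

**Two Static Structures.** The dictionary is assembled from the next two lemmas.

**Lemma 7 (Groups).** *For each $1\le k\le2B$, the good $k$-subsets of a group can be encoded in a format $(H_k,W,\dots,W)$ with $O(k)$ symbols and size $N_k\le(1+n^{-2})\binom Vk$. Given $k$, a query takes $O(1)$ time. Encoding a sorted list of keys and decoding it both take $O(k)$ time.*

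**Lemma 8 (Zones).** *Call a subset of a zone* balanced *if it is good and every group holds between $B-\Delta$ and $B+\Delta$ of its keys. There is a number $F$, depending only on the parameters, for which the following hold.*

1. *A balanced set of $j$ keys has a representation with a fixed part of $F$ words and a variable part of $O(\Gamma\Delta)$ words. Together they take at most $\Lambda(\Gamma,j)+O(L^2)$ bits, including a pointer to the variable part.*
2. *A query takes $O(1)$ time.*
3. *The representation can be built from the sorted keys, and decoded, in $O(\Gamma B)$ time.*
4. *A sorted list of $\mu\ge0$ new keys can be added in $O(\mu B+\Gamma L^{10})$ time, provided the result is balanced. The fixed part is changed in place, and the new variable part is produced in scratch space.*

*All these procedures use $O(\Gamma B)=O(n/s)$ words of scratch space.*

Section 4 derives Theorem 5 from these lemmas. Sections 5 and 6 prove them.

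### 3.2 The Succinct Static Dictionaries

**Theorem 9 (Static dictionary, formal).** *Given $n$ keys from $[u]$, a dictionary with $\mathrm{OPT}+n^\epsilon$ bits and worst-case constant query time can be built in $O(n)$ expected time, using $O(n)$ words of working memory. Its answers are always correct.*

*Proof.* Apply Theorem 5 with $s=1$ and with $\epsilon/2$ in place of $\epsilon$. Insert all the keys, and restart with fresh random bits if a failure is reported. ∎

## 4 Insertion Upper Bound

This section proves Theorem 5. Apart from $O(1)$ global words, the memory consists of $s$ *slots*, one per zone. Each slot has
$$Z=\big\lceil(\Lambda(\Gamma,\Gamma B)+c_2L^2)/w\big\rceil$$
words, where $c_2$ is a large constant. By (2), this meets the space bound.

### 4.1 The First $n_1$ Insertions

Each slot is divided evenly among its bins, so a bin receives at least $\Lambda(\gamma,\gamma B)-w$ bits. A bin holds one sealed block and one open block, and a query searches both.

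**The Sealed Block.** For each group we store its size, its encoding from Lemma 7, and a pointer to that encoding. By (1), a sealed block with $j$ keys takes $\Lambda(\gamma,j)+O(\gamma L)$ bits. Writing $r=\gamma B-j$, the bin therefore has at least $r\log q-O(\gamma L)$ bits left.

**The Open Block.** New keys are appended to an array. The bin is known, so a key takes $\lceil\log(\gamma V)\rceil=\log q+O(\log L)$ bits.

To search the array, let $M=\lceil\gamma B\rceil$ and hash the keys to fingerprints in $[M^3]$ with a universal hash function. A dynamic perfect hash table with words of $O(\log L)$ bits maps each fingerprint to its position in the array. A query looks up its fingerprint and compares itself with the key at that position.

If a new key causes a fingerprint collision, we resample the function until it is injective on the block, and we rebuild the table. This takes $O(M)$ expected time. At all times the function is distributed as a universal function conditioned on being injective on the block, an event of probability at least $1/2$. So an insertion causes a rebuild with probability $O(M^{-2})$.

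An open block of capacity $\mu$ thus has constant query time and expected amortized constant insertion time. Its size is
$$\mu(\log q+O(\log L))+O(L)\le\mu(1+1/b)\log q+O(L)$$
bits. We choose
$$\mu=\lfloor(1-1/b)\,r-c_3\gamma\rfloor .$$
The open block then takes at most $(r-c_3\gamma)\log q+O(L)$ bits. It fits in the bin once $c_3$ is a large enough integer constant. We set $c_1=2c_3+5$.

**Sealing.** When the open block is full, we decode the bin into scratch space and sort its keys. We write them all back as one sealed block and start an empty open block. This takes $O(\gamma B)$ time.

**Claim 10.** *Unless a failure is reported, every open block has capacity $\mu\ge1$, and every bin is sealed at most 25 times.*

*Proof.* By Lemma 6(1), we always have $r\ge(2c_3+4)\gamma$. This gives $\mu\ge1$.

Sealing replaces $r$ by $r-\mu\le r/b+c_3\gamma+1$. Initially $r=\gamma B$, and $b^{26}\ge L^{13}\ge B$. After 26 sealings we would therefore have
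$$r\le\gamma B/b^{26}+2(c_3\gamma+1)\le(2c_3+3)\gamma,$$
which is impossible. ∎

A bin is first sealed only after it has received at least $\gamma B/2$ keys. Hence sealing costs $O(1)$ amortized time per insertion. Initializing the bins touches $O(G+n\log L/L)=o(n)$ words.

### 4.2 The Last $c_1G$ Insertions

**Changing the Representation.** After insertion $n_1$, every zone is balanced and has at most $\Gamma B$ keys. We decode the zones one at a time and rewrite each as in Lemma 8. The result fits in the zone's own slot, with the fixed part in the first $F$ words. This takes $O(n)$ time in total.

We now view the last $Z-F$ words of all the slots as a single array, the *pool*. An address in the pool is translated with one division. We slide the variable parts to the left end of the pool.

By Lemma 8(1) and the additivity of $\Lambda$, whenever the zones hold $j$ keys in total, the pool has at least
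$$(n-j)\log q+(c_2-O(1))L^2\tag{3}$$
bits not occupied by variable parts.

**The Open Block.** There is now a single open block, at the right end of the pool. It consists of a list of keys and a dynamic perfect hash table on them. A query searches this block and its own zone.

If the zones hold $n-r$ keys, the open block has capacity $\mu=\lceil c_4r\rceil$ and takes $O(\mu)$ words. We choose the constant $0<c_4<1$ small enough that the block's size plus $\mu\log q$ is at most $r\log q+O(L)$ bits. By (3), the open block then fits beside the variable parts, even after the zones have absorbed its $\mu$ keys.

**Sealing.** When the open block is full, we proceed as follows.

1. Heapsort its list of keys.
2. Slide the variable parts to the right until they touch the open block.
3. Process the zones from left to right. Add each zone's new keys by Lemma 8(4), discard its old variable part, and append the new one to those already rewritten at the left end of the pool.
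4. Start a new open block, if $r$ is still positive.

During step 3 the zones hold at most $n-r+\mu$ keys. By (3), the rewritten parts never overlap the parts still waiting to be processed.

**Running Time.** One sealing takes $O(\mu B+GL^{10})$ time. The capacities $\mu$ sum to $c_1G$. There are $O(L)$ sealings, because each one multiplies $r$ by at most $1-c_4$. The total time is
$$O(GB+GL^{11})=O(n),$$
since $GB=n$ and $B\ge L^{12}$.

As $n_1\ge n/2$, all the work in this subsection is $O(1)$ amortized per insertion. The failure bound is Lemma 6. This proves Theorem 5. ∎

## 5 Succinct Encoding of a Group

We prove Lemma 7. Yu [Yu20] obtained the same space and query bounds, building on [Pat08]. We also need linear-time encoding and decoding, so we give a full construction.

The first tool is a version of the information carriers of [DPT10]. It is proved in Appendix B.

**Lemma 11 (Change of format).** *Consider a source format and a target format with $m\le\mathrm{polylog}\,n$ symbols in total. Suppose that every target alphabet except possibly the first has size at least $n$. Suppose also that the size of the target is at least $1+n^{-3}$ times the size of the source.*

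*Then source encodings can be mapped injectively to target encodings. Given a table of $O(m)$ words, the map and its inverse take $O(m)$ time. Each source symbol can be recovered from $O(1)$ target symbols in $O(1)$ time.*

**Selection.** Suppose a family is the disjoint union of at most $n^\delta$ classes, and class $\phi$ is encoded in a format of size $N_\phi$. For each class, choose a *tail*: a format of some size $Y_\phi$ whose alphabets all have size at least $n$. Put
$$H_\phi=\lceil(1+n^{-3})N_\phi/Y_\phi\rceil,\qquad H=\sum_\phi H_\phi,$$
and suppose that $H\le n^{O(1)}$.

By Lemma 11, we convert class $\phi$ to one symbol in $[H_\phi]$ followed by its tail. We shift that symbol into an interval of $[H]$ reserved for $\phi$, and call it the *head*.

A trie of degree $n^\delta$ on the interval endpoints has constant depth and takes $O(n^{2\delta})$ words. It finds $\phi$ from the head in constant time. Hence the class, and any symbol of the original encoding, can be read in constant time.

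**Claim 12.** *Let $N=\sum_\phi N_\phi$. The union of the classes can be encoded, with the same access guarantees, in a format $(H,W,\dots,W)$ of size at most $(1+2n^{-3})N$, where $H\le2n^4W$.*

*Proof.* If $N<n^4$, use a single symbol in $[N]$ and a mixed-radix representation within each class.

Otherwise, let $m$ be the largest integer with $W^m\le N/n^4$. Give every class the tail consisting of $m$ symbols from $[W]$. Then
$$H\le(1+n^{-3})N/W^m+n^\delta\le(1+2n^{-3})N/W^m,$$
and $N/W^m<n^4W$. ∎

**Leaves.** Consider a good set of $j\ge1$ strings in $\{0,1\}^v$. Its *shape* is its compacted trie, together with the depths of the branching nodes but without edge labels.

The shape is determined by the lengths of the longest common prefixes of consecutive strings. This list takes at most $j_0\lceil\log(v+1)\rceil\le\delta L$ bits, by the choice of $\lambda$. So there are at most $n^\delta$ shapes, and tables may be indexed by them. The shape determines the number of shared prefixes, and hence whether the set is good.

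Given the shape, the first bit after each branching node is forced and all other edge bits are free. The sets of that shape correspond bijectively to the assignments of the free bits.

Call a free bit *inner* if its edge ends at a branching node. This includes the edge above the topmost branching node. Distinct inner bits follow distinct shared prefixes, so there are at most $c_0L$ of them. We store all inner bits as one symbol, and the free bits of each terminal edge as one symbol. The sizes of these formats sum to at most $\binom{2^v}j$. We combine them by Claim 12, with the shapes as classes.

To query a string $y$, we read the shape and find the unique trie path that agrees with $y$ at its branching nodes. For this, cut $y$ into $O(1)$ chunks of at most $\delta L$ bits. For each chunk, a table gives the bit mask of the paths consistent with that chunk. We intersect these masks.

We then rebuild the string on this path and compare it with $y$. The string is the bitwise OR of its forced bits, its terminal bits and its inner bits. The inner bits are moved into position by one table lookup per chunk of the inner symbol. All of this takes constant time.

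Decoding rebuilds all $j$ strings in this way. Encoding computes the shape from the sorted list, and copies each edge label from one string below that edge. Both take $O(j)$ time.

**Internal Nodes.** Place a complete $b$-ary tree of height $h$ over the leaves of the group. Consider a node with $1\le k\le2B$ keys below it. Its class is the vector of the key counts of its children. This vector takes $b\lceil\log(2B+1)\rceil\le\delta L$ bits.

For each vector realized by a good set, we concatenate the encodings of the nonempty children. We combine these classes by Claim 12.

Let $\theta_i$ be the largest ratio, at height $i$, between the size of the format for $k$ keys and $\binom{b^i2^v}{k}$. Then $\theta_0\le1+2n^{-3}$. Vandermonde's identity gives $\theta_{i+1}\le(1+2n^{-3})\theta_i^{\,b}$. Hence
$$\theta_h\le(1+2n^{-3})^{(h+1)b^h}\le1+n^{-2}.$$

A format for $k$ keys has size at most $2V^k$, so it has $O(k)$ symbols. A query follows one root-to-leaf path. Each level multiplies the cost of reading a symbol by a constant, and $h$ is constant, so the query takes $O(1)$ time.

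Encoding and decoding visit only nonempty nodes and take $O(k)$ time per level. There are $\mathrm{polylog}\,n$ pairs of a height and a key count, so the tables fit the bound of Section 2.2. This proves Lemma 7. ∎

## 6 Succinct Encoding of a Zone

We prove Lemma 8.

### 6.1 Augmented Retrieval from the Fourier Transform

Augmented retrieval stores values at an arbitrary set of positions together with an ordinary array, with no redundancy [HLY+25]. The following version is deterministic and can be built quickly.

**Lemma 13.** *Let $p\le n^{O(1)}$ be a prime, and let $K=3^d\le n$ divide $p-1$, where $d\ge1$. Suppose we are given vectors $e_1,\dots,e_d\in\mathbb F_p^K$, a set $P\subseteq[K]$, and values $g_a\in\mathbb F_p$ for $a\in P$.*

*These can be represented by $dK+|P|$ field elements, without storing $P$. Given $|P|$, any entry of any $e_i$, and any $g_a$ with $a\in P$, can be read in constant time. The representation is built in $O(KL^3)$ time with $O(KL)$ words.*

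*Proof.* Let $\omega$ be a primitive $K$-th root of unity. Any power of $\omega$ is a product of $O(1)$ tabulated powers.

We use the radix-3 fast Fourier transform. For $1\le i\le d$, put $\ell=K/3^i$ and define the linear map $M_i$ by
$$(M_iY)[3\ell a+\ell j+r]=\sum_{j'=0}^2\omega^{3^{i-1}j(r+\ell j')}\,Y[3\ell a+\ell j'+r],$$
for $a\in[3^{i-1}]$, $j\in[3]$ and $r\in[\ell]$. If $z$ is the coefficient vector of a polynomial, then $(M_d\cdots M_1z)[a]$ is its value at $\omega^{\mathrm{rev}(a)}$. Here $\mathrm{rev}$ reverses the $d$ ternary digits.

Given a vector $z$ that is zero outside its first $|P|$ entries, define
$$Y_0=z,\qquad Y_i=M_iY_{i-1}+e_i\quad(1\le i\le d).$$
Then $Y_d=M_d\cdots M_1z+y$, where $y$ depends only on the $e_i$. We compute $y$ by running the recurrence with $z=0$.

Next we interpolate the polynomial of degree less than $|P|$ that takes the value $g_a-y[a]$ at $\omega^{\mathrm{rev}(a)}$ for each $a\in P$. These points are distinct, so the polynomial exists. Let $z$ be its coefficient vector, and run the recurrence again.

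We store the first $|P|$ entries of $z$ and all of $Y_1,\dots,Y_d$. Then $g_a=Y_d[a]$ for $a\in P$. Each entry of $e_i=Y_i-M_iY_{i-1}$ is computed from at most four stored elements. ∎

### 6.2 Matching the Alphabets

Each additional key should cost $\log q$ bits, but $q$ need not be close enough to a suitable prime. We therefore use two primes that approximate consecutive powers of $q$.

Let $t$ be the least integer with $q^t\ge n^{12}$, so that $t=O(1)$. Let $Q$ be the least power of 3 that is at least $n$. We choose primes $p_1,p_2\equiv1\pmod Q$ with
$$1\le p_1/q^t\le1+n^{-3},\qquad 1\le p_2/q^{t+1}\le1+n^{-3}.$$

To see that they exist, apply Gallagher's theorem with $x\in\{q^t,q^{t+1}\}$ and $y=x/n^3$. The hypothesis $Qx^{0.61}\le y$ holds because $x\ge n^{12}$. Proper prime powers contribute only $O(\sqrt x\,L^2)=o(y/Q)$ to $\psi$. So an $\Omega(1/L)$ fraction of the integers congruent to 1 modulo $Q$ in each interval are prime. Random sampling finds the primes, and the required roots of unity, in expected polylogarithmic time.

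Put
$$k_0=\lfloor B-\Delta\rfloor-t^2,\qquad D=\lceil3\Delta\rceil,\qquad J=3D\lceil L\rceil .$$
For each integer $k\in[B-\Delta,B+\Delta]$, write
$$k-k_0=t\,a_1(k)+(t+1)\,a_2(k),\qquad\text{where } a_2(k)=(k-k_0)\bmod t.$$
Since $k-k_0\ge t^2$, both $a_1(k)$ and $a_2(k)$ are integers in $[0,D]$. Define
$$N^*=\sum_k N_k\,p_1^{-a_1(k)}p_2^{-a_2(k)},$$
where the sum is over these values of $k$. By Lemma 7 and (1),
$$N^*\le(1+n^{-2})\,q^{k_0}E.\tag{4}$$

We also have $N_k\ge2^{vk}$, because a set with one key in each of $k$ fixed leaves is good. Hence $\log N^*=\Omega(BL)$, while $\log (p_1p_2)^J=O(L^9)$. So there is a largest integer $m\ge0$ such that
$$Y:=(p_1p_2)^JW^m\le N^*/n^4,$$
and $m=O(B)$.

Now apply the selection step of Section 5, with the group size $k$ as the class. The tail of class $k$ consists of

- $m$ *plain* symbols from $[W]$;
- $J$ *carrier* symbols from $[p_i]$, for each $i\in\{1,2\}$;
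- $a_i(k)$ *extra* symbols from $[p_i]$, for each $i\in\{1,2\}$.

The head alphabet satisfies
$$H\le(1+n^{-3})N^*/Y+2\Delta+1\le(1+2n^{-3})N^*/Y\le2n^4W.$$
By (4) and the choice of the primes, the total length of a group with $k$ keys is
$$\log(HY)+a_1(k)\log p_1+a_2(k)\log p_2\le\Lambda(1,k)+O(n^{-2}).\tag{5}$$
Only the number of extra symbols depends on $k$, and the head reveals $k$.

### 6.3 The Representation

Let $K=3^d$ be the least power of 3 that is at least $\Gamma D$. Then $K<3\Gamma D\le n$, so $K$ divides $Q$. Also $dK\le\Gamma J$.

For each $i\in\{1,2\}$ we apply Lemma 13 over $\mathbb F_{p_i}$. The vectors $e_1,\dots,e_d$ consist of the first $dK$ carriers of the zone. The $a$-th extra symbol of the $g$-th group, counting both from zero, is assigned position $gD+a$. These positions form the set $P$.

The **fixed part** contains

- a packed vector of the $\Gamma$ heads;
- the plain symbols, written in binary;
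- for each prime, a packed vector of $\Gamma J$ entries, holding $Y_1,\dots,Y_d$ and the remaining carriers;
- the two values of $|P|$, and a pointer to the variable part.

The **variable part** contains, for each prime, a packed vector of the $|P|$ stored entries of $z$. It takes $O(\Gamma\Delta)$ words.

For each prime, the number of stored field elements equals the number of carriers and extra symbols. Summing (5) over the groups and adding the overhead of five packed vectors gives $\Lambda(\Gamma,j)+O(L^2)$ bits.

**Query.** We read the group's head and obtain $k$. This tells us which extra symbols exist. Every symbol of the group can then be read in constant time, either directly or by Lemma 13. We simulate the query of Lemma 7.

**Construction and Decoding.** Encoding or decoding all the groups takes $O(\Gamma B)$ time. The two applications of Lemma 13 take $O(KL^3)=O(\Gamma L^{10})$ time, which is $O(\Gamma B)$.

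**Adding Keys.** We first copy all carriers and extra symbols to scratch space, in $O(\Gamma J)$ time. For each group that receives keys, we decode it, merge in the new keys and encode it again, in $O(B)$ time. Its head and plain symbols are overwritten in place. Its carriers and extra symbols are updated in scratch space.

Finally we apply Lemma 13 again for both primes. The total time is $O(\mu B+\Gamma L^{10})$, and the scratch space is $O(\Gamma B)$ words. This proves Lemma 8. ∎

## 7 Upper Bounds in the Cell-Probe Model

In the cell-probe model only memory accesses are charged. We allow a shared read-only random string.

**Theorem 14.** *There is an incremental dictionary with $\mathrm{OPT}+\mathrm{polylog}\,n$ bits that is always correct. The first $i$ insertions make $O(i)$ probes in expectation. Each query makes $O(1)$ probes in expectation, and with probability at least $1-n^{-2}$ every query makes $O(1)$ probes.*

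*Proof.* Apply Theorem 5 with $s=1$ and $C=2$. Tables and scratch space are free in this model. The permutation of the keys is read from the shared random string.

An insertion commits its writes only if it does not fail. If it would fail, it reads the whole memory, decodes the set and adds the new key. It then sets a flag and stores the rank of the set among all subsets of $[u']$ of size at most $n$. This takes $\log\binom{u'}n+O(1)$ bits.

Once the flag is set, each operation reads the whole memory, making $O(n)$ probes. The flag is set with probability at most $n^{-2}$, so this adds $o(1)$ expected probes per operation. ∎

With deletions, the same redundancy requires $\Omega(\log n)$ expected probes per operation [LLYZ23].

## A Proof of Lemma 6

Condition on $f_0,f_1,f_2$ being $\kappa$-wise independent. This excludes probability at most $3n^{-C-3}$.

Fix $i\in\{0,1,2\}$ and a target for the first $i+1$ coordinates, that is, a bin, a group or a leaf. For each suffix $(x_{i+1},\dots,x_3)$, exactly one key with that suffix is mapped to the target. It is found by solving for $x_i,\dots,x_0$ in that order.

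The first $i+1$ coordinates of this key are uniform. Distinct suffixes evaluate each of $f_i,\dots,f_0$ at distinct arguments, so these keys are $\kappa$-wise independent. For any fixed key set, the load of the target is therefore a sum of $\kappa$-wise independent indicators. Its mean is the size of the set divided by the number of targets.

**Bins and Groups.** After $n_1$ insertions, a bin has mean load $\gamma(B-c_1)$ and a group has mean load $B-c_1$. After $n$ insertions, a group has mean load $B$.

Apply Theorem 4 with $a=\gamma$ for bins and $a=\Delta/2$ for groups. In both cases $(\kappa\nu+\kappa^2)/a^2=O(1/L)$. Each deviation therefore has probability $n^{-\omega(1)}$. A union bound gives statements 1 and 2.

**Leaves.** The mean load of a leaf is $B/b^h\le L^{-\lambda}$. Since $j_0\le\kappa$, a union bound over sets of $j_0$ indicators shows that the load reaches $j_0$ with probability at most $L^{-\lambda j_0}\le n^{-C-3}$.

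Now fix $f_0,f_1,f_2$ and consider a leaf with $j\le j_0$ keys. These keys have distinct coordinates $x_3$. Their images under $\sigma$ are thus within distance $n^{-C-3}$ of $j$ uniform distinct strings.

First consider independent uniform strings, revealed one at a time. The new shared prefixes created by a string are those of its prefixes that had exactly one earlier extension. They form a path, and each one after the first requires one more bit of agreement with that earlier string. Conditioned on the earlier strings, their number is dominated by a variable $X$ with $\Pr[X=x]=2^{-x}$ for $x\ge1$.

Since $\mathbb E[(3/2)^X]=3$, there are more than $c_0L$ shared prefixes with probability at most
$$3^{j_0}(2/3)^{c_0L}\le n^{-C-3},$$
for a large enough $c_0$. The strings are distinct with probability at least $1/2$, so conditioning on distinctness at most doubles this bound.

Each leaf is therefore bad with probability $O(n^{-C-3})$. There are at most $n^2$ leaves, which gives statement 3. The total failure probability is $O(n^{-C-1})\le n^{-C}$. ∎

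## B Proof of Lemma 11

Let $M=n^{O(1)}$ bound all the alphabet sizes, and put $T=n^4$. Greedily merge consecutive source symbols into blocks $x_1,\dots,x_r$ whose alphabet sizes $X_i$ lie in $[T^2M,T^2M^2)$. The leftover symbols form an initial *carry* $z_0\in[Z_0]$, where $1\le Z_0<T^2M$.

In step $i$, take the shortest run of next unused target symbols whose alphabet sizes have product $Y_i\ge TZ_{i-1}$. Then $Y_i<TZ_{i-1}M$, so $d_i=\lfloor Y_i/Z_{i-1}\rfloor$ lies in $[T,TM)$. Write
$$z_{i-1}+Z_{i-1}\,(x_i\bmod d_i)$$
into this run. The new carry is $z_i=\lfloor x_i/d_i\rfloor$, with alphabet size $Z_i=\lceil X_i/d_i\rceil$.

Since $d_i\ge T$ and $X_i/d_i\ge T$, we have
$$Y_i\le(1+1/T)Z_{i-1}d_i,\qquad Z_i\le(1+1/T)X_i/d_i .$$
By induction,
$$Y_1\cdots Y_i\,Z_i\le(1+1/T)^{2i}\,Z_0X_1\cdots X_i .$$

We have $(1+1/T)^{2r}\le1+n^{-3}$. So after step $i\ge0$, the alphabet sizes of the unused target symbols have product at least $Z_iX_{i+1}\cdots X_r$. For $i<r$, this shows that the next run exists. For $i=r$, it shows that the last carry fits, and we write it into a shortest run that can hold it. Any remaining target symbols are set to zero.

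Every run has product $n^{O(1)}$, and all target alphabets but the first have size at least $n$. Hence every run has $O(1)$ symbols.

Run $i$ reveals $z_{i-1}$ and $x_i\bmod d_i$, and run $i+1$ reveals $z_i$. So each block, including the initial carry, is recovered from at most two runs. A source symbol is extracted from its block by one division and one remainder operation. The run boundaries and all divisors depend only on the two formats, and they make up the table. ∎
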